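\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\D{{\mathbb D}}
\def\eps{\varepsilon}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\ad{\operatorname{ad}}

\begin{document}
\title{Counterexamples to Moffatt's magnetic relaxation conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moffatt conjectured that a magnetic field frozen into a viscous fluid tends to a stationary Euler flow as time goes to infinity. We show that this is false on $\T^3$. For the magnetic relaxation equations with any regularization parameter $\gamma\geq1$, and for the viscous non-resistive MHD system, we construct a global solution with smooth velocity whose piecewise smooth magnetic field converges weakly to a smooth field that is \emph{not} an equilibrium. For the relaxation equations with $\gamma>2$ we also construct \emph{smooth} solutions, starting arbitrarily close to a uniform field, which have no weak limit, or no subsequence converging in $L^2$. In dimension four and higher the same method gives smooth solutions whose weak limit is not an equilibrium.
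\end{abstract}

\maketitle

\section{Introduction}

Arnold \cite{Ar74} proposed to produce stationary Euler flows of given topology by dissipation. One regards a divergence free field as a magnetic field in a viscous, perfectly conducting fluid. The motion preserves the field lines and removes energy for as long as the Lorentz force is not a gradient. Moffatt \cite{Mo85,Mo21} developed this idea, and conjectured that the field converges to an equilibrium, possibly one with current sheets.

We study this conjecture on $\T^d=(\R/2\pi\Z)^d$ for the system
\begin{equation}\label{MRE}
\left\{\begin{aligned}
\partial_tB+u\cdot\nabla B&=B\cdot\nabla u,\\
\kappa(\partial_tu+u\cdot\nabla u)+(-\Delta)^\gamma u&=B\cdot\nabla B+\nabla P,\\
\div u=\div B&=0,
\end{aligned}\right.
\end{equation}
where $u$ has zero mean and $\kappa\in\{0,1\}$. For $\kappa=0$ these are the magnetic relaxation equations (MRE) of Beekie, Friedlander and Vicol \cite{BFV}. For $\kappa=\gamma=1$ this is the viscous non-resistive MHD system of Arnold and Moffatt. The basis of the conjecture is the identity
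\begin{equation}\label{energy}
\frac{d}{dt}\big(\|B\|_{L^2}^2+\kappa\|u\|_{L^2}^2\big)=-2\|u\|_{\dot H^\gamma}^2.
\end{equation}

Let us recall what is known. For $\gamma>d/2+1$, smooth solutions of MRE are global and their velocity tends to zero \cite[Theorems 3.1 and 4.1]{BFV}. Global regularity for $\gamma=d/2+1$ is due to Bae, Kwon and Shin \cite{BKS} and to Tan \cite{Tan}. Tan also proved existence and uniqueness of weak solutions, and decay of the velocity, for $B_0\in L^2$ if $\gamma>d/2+1$ and for $B_0\in L^{2+\eps}$ if $\gamma=d/2+1$. These works leave the behavior of $B$ open. In particular, \cite[Remark 4.2]{BFV} raises the questions whether energy can be lost in the weak limit, and whether weak limit points are equilibria. For MHD, N\'u\~nez \cite{Nu07} pointed out that a weak limit might not exist; see also \cite{LM25}.

Relaxation has been proved for $\gamma=0$ near certain planar shear flows and for some two-and-a-half dimensional fields \cite{BFV,MN25}. For MHD, Ciampa and Luc\`a \cite{CL26} constructed infinite dimensional families of solutions converging to any small regular equilibrium. Constantin and Pasqualotto \cite{CP23} obtained equilibria from a Voigt regularization, which does not preserve the field lines. On the negative side, the current may grow without bound \cite[Section 6]{BFV}, and Enciso and Peralta-Salas \cite{EP} found fields that are not topologically equivalent to any regular equilibrium. Neither fact excludes convergence in $L^2$ to an equilibrium with current sheets.

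Our goal is to disprove the conjecture even when singular equilibria and weak convergence are allowed.

\begin{definition}
An equilibrium is a divergence free field $B\in L^2(\T^d)$ with $\P\div(B\otimes B)=0$, where $\P$ is the Leray projector.
\end{definition}

\subsection{Main results}
The first theorem shows that the relaxed state need not be an equilibrium.

\begin{theorem}\label{Th1}
Let $d=3$, $\gamma\geq1$ and $\kappa\in\{0,1\}$. There is a global weak solution $(B,u)$ of \eqref{MRE}, with $u(0)=0$ if $\kappa=1$, such that:
\begin{enumerate}[\rm(i)]
\item $B_0$ is obtained from a smooth field by reversing its sign in one flux tube;
\item $u\in C^\infty([0,\infty)\times\T^3)$, the field $B(t)$ is the push-forward of $B_0$ by the flow of $u$, and \eqref{energy} holds;
\item as $t\to\infty$, $u(t)\to0$ in $L^2$ and $B(t)\rightharpoonup B_\infty$ weakly in $L^2$, where
\[
B_\infty\in C^\infty(\T^3),\qquad \P\div(B_\infty\otimes B_\infty)\neq0.
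\]
\end{enumerate}
\end{theorem}

For $\kappa=0$ and $\gamma\geq5/2$, this is the only finite-energy weak solution with datum $B_0$, by \cite{Tan}. The second theorem shows that smoothness of the datum does not restore convergence.

\begin{theorem}\label{Th2}
Let $\kappa=0$ and $\gamma>2$. For each of the following properties, every $C^\infty$ neighborhood of the uniform field $e_d$ contains a datum whose solution is global, smooth, and has that property.
\begin{enumerate}[\rm(a)]
\item $d=3$, and $B(t)\rightharpoonup B_\infty$ with $\|B_\infty\|_{L^2}<\lim_{t\to\infty}\|B(t)\|_{L^2}$. Thus $B(t_n)$ does not converge in $L^2$ for any sequence $t_n\to\infty$.
\item $d=3$, and $B(t)$ has no limit in the sense of distributions as $t\to\infty$.
\item $d\geq4$, and $B(t)$ converges weakly to a field that is not an equilibrium.
\end{enumerate}
\end{theorem}

\subsection{A few remarks on the main results}
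Both theorems cover the whole range $\gamma\geq5/2$ in which the three dimensional MRE are known to be globally well-posed. The solutions in Theorem \ref{Th2}(a) have $\int_0^\infty\|\nabla u\|_{L^\infty}dt=\infty$, which also answers the question in \cite[Remark 4.3]{BFV}. We do not decide whether a \emph{smooth} solution on $\T^3$ can have a weak limit point that is not an equilibrium. Nor do we decide the conjecture for $d=2$, or for smooth data when $\gamma\leq2$ or $\kappa=1$.

The two constructions share one principle. A very weak field can displace the fluid by a definite amount, provided it is given enough time. A sequence of weaker and weaker fields fits into a smooth datum, and keeps shearing the fluid forever. This mixes a field of fixed strength without changing its energy. In Theorem \ref{Th1} the problem reduces to a linear one, and the difficulty is to make the successive displacements add up. In Theorem \ref{Th2} the weak fields relax nonlinearly. There the main point is an estimate that is uniform with respect to the stronger fields left by the earlier stages.

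Several ingredients come from earlier work. The two-and-a-half dimensional reduction is that of \cite{BFV,MN25}, and goes back for the Euler equations to DiPerna and Majda \cite{DM87} among others. Multiplication by a first integral is a known symmetry of stationary MHD \cite{Bo01}. Successively smaller perturbations acting on longer times are in the spirit of Anosov and Katok \cite{AK70}. The mean flow produced by a small wave is reminiscent of Taylor's swimming sheet \cite{Ta51}. We use the Lagrangian framework of Ebin and Marsden \cite{EM70}, with the fractional Laplacian written as a singular integral as in \cite{Tan}, and the Lyapunov--Perron method, which was applied to magnetic relaxation in \cite{CL26}. Smooth steady flows with stagnant regions are obtained from non-Lipschitz elliptic equations in \cite{EF26}; Appendix \ref{A} uses the same device.

\subsection*{Notation}
We write $p=(x,y)\in\T^2$ and $(p,z)\in\T^3$. We set $\nabla^\perp=(-\partial_y,\partial_x)$ and $A=(-\Delta)^\gamma$. A dot is a time derivative, $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing, and $X_*$ denotes the push-forward of vector fields. We recall that the kernel of $A^{-1}$ on a torus is real analytic away from the origin, as one sees from $A^{-1}=c_\gamma\int_0^\infty t^{\gamma-1}e^{t\Delta}dt$ on functions of zero mean.

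\subsection*{Structure of the paper}
Theorem \ref{Th1} is proved in Section \ref{S2}. Theorem \ref{Th2} is proved in Section \ref{S3}, using a proposition established in Section \ref{S4}. Appendix \ref{A} constructs the steady flow needed in Section \ref{S2}.

\section{Proof of Theorem \ref{Th1}}\label{S2}

In this section $\gamma\geq1$ and $\kappa\in\{0,1\}$. We start from a planar equilibrium made of a wavy jet and a stagnant strip. It is constructed in Appendix \ref{A}.

\begin{proposition}\label{P-jet}
There is $\phi\in C^\infty(\T^2)$, $\phi\geq0$, with the following properties. The set $\mathcal O=\{\phi>0\}$ equals $\{|y|<y_+(x)\}$ for a piecewise monotone $y_+:\T\to(0,1]$, and $\phi$ is real analytic in $\mathcal O$. The field $V_0=\nabla^\perp\phi$ satisfies $V_0\cdot\nabla V_0+\nabla P_0=0$, and $V_0\cdot\nabla P_0$ does not vanish identically on any open subset of $\mathcal O$.
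\end{proposition}

By a \emph{regular annulus} we mean a component $\Omega$ of $\phi^{-1}(I)$, where $I$ is an open interval whose closure consists of positive regular values of $\phi$.

Let $V$ be a smooth equilibrium on $\T^2$, let $D=V\cdot\nabla$, and let $\beta\in C^\infty(\T^2)$. The map $(p,z)\mapsto(p,z+\xi(t,p))$ is the flow of $u=\dot\xi e_3$, and it carries the field $(V,\beta)$ to $(V,\beta+D\xi)$. We obtain a solution of \eqref{MRE} if $\xi$ has zero mean and
\begin{equation}\label{xi}
\kappa\ddot\xi+A\dot\xi=D(\beta+D\xi),\qquad \xi(0)=\kappa\dot\xi(0)=0.
\end{equation}
The key fact is that this flow can shear the jet indefinitely.

\begin{proposition}\label{P-drift}
There are a smooth equilibrium $V$ and a smooth function $\beta$, with $V=V_0$ and $\beta=0$ in $\mathcal O$, for which the smooth solution of \eqref{xi} has the following properties as $t\to\infty$. First, $\beta+D\xi\to0$ and $\dot\xi\to0$ in $L^2(\T^2)$. Second, there are a regular annulus $\Omega$, a function $w\in C^1(\bar I)$ with nowhere vanishing derivative, and numbers $M(t)\to\infty$, such that $\xi(t)-M(t)w(\phi)$ converges in $L^2(\Omega)$.
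\end{proposition}

\subsection{Reversing a flux tube}
We first deduce Theorem \ref{Th1}. Take $\vartheta\in C_c^\infty(I)$ with $0\leq\vartheta\leq1/4$, such that $\{\vartheta>0\}$ is a nonempty interval. Let $\chi=-1$ in the tube
\[
\{(p,z):\ p\in\Omega,\ |z|<\pi\vartheta(\phi(p))\},
\]
and $\chi=1$ elsewhere. The tube is invariant under the flow of $(V,\beta)$, so $B_0=\chi\,(V,\beta)$ is divergence free. Its push-forward by the flow of $u=\dot\xi e_3$ is
\[
B(t)=\chi(p,z-\xi(t,p))\,(V,\beta+D\xi).
\]
This field solves the induction equation. Since $\chi^2=1$, the tensor $B\otimes B$ is the same as for the smooth solution $(V,\beta+D\xi)$. Hence the momentum equation and \eqref{energy} hold.

Expand $\chi=\sum_j\chi_j(p)e^{ijz}$. For $j\neq0$ the coefficient $\chi_j$ is supported in $\Omega$. Since $\nabla(w\circ\phi)\neq0$ in $\Omega$, Proposition \ref{P-drift} and the Riemann--Lebesgue lemma give $\chi_je^{-ij\xi(t)}\rightharpoonup0$. Therefore
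\[
B(t)\rightharpoonup B_\infty=(\chi_0V,0),\qquad \chi_0=1-2\vartheta(\phi)\mathbf 1_\Omega .
\]
This field is smooth. In $\Omega\times\T$ we have $B_\infty\cdot\nabla B_\infty=-\chi_0^2\nabla P_0$. Up to sign, the vertical component of its curl is $4\chi_0\,\vartheta'(\phi)\,V_0\cdot\nabla P_0$, which is not identically zero by Proposition \ref{P-jet}. This proves Theorem \ref{Th1}. \qed

\subsection{The linear equation}
Let $H$ be the space of functions in $H^\gamma(\T^2)$ with zero mean, with the inner product $\langle A\,\cdot,\cdot\rangle$. Orthogonality in this section refers to $H$. For a smooth divergence free $V$, consider
\begin{equation}\label{lin}
\kappa\ddot\omega+A\dot\omega=D^2\omega.
\end{equation}
The operator $D^2$ maps $H^{s+\gamma}$ to $H^{s-\gamma}$. So \eqref{lin} is a linear ODE in every $H^s$ if $\kappa=0$, and a parabolic equation for $\dot\omega$ with a Volterra perturbation if $\kappa=1$. It is globally well-posed for $(\omega,\kappa\dot\omega)\in H\times L^2$, and smooth data and forces give smooth solutions. On bounded time intervals, the solution in $H\times L^2$ depends continuously on $V\in L^\infty$. We say that $\omega$ \emph{starts from} $\zeta$ if $\omega(0)=\zeta$ and $\kappa\dot\omega(0)=0$.

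\begin{lemma}\label{L-lin}
Solutions of \eqref{lin} have the following properties.
\begin{enumerate}[\rm(i)]
\item The energy $e=\|D\omega\|_{L^2}^2+\kappa\|\dot\omega\|_{L^2}^2$ satisfies $\dot e=-2\|\dot\omega\|_H^2$ and tends to zero.
\item The solution operators on $H\times L^2$ are bounded uniformly in $t\geq0$, by a constant depending only on an upper bound for $\|V\|_{L^\infty}$.
\item The projection of $\omega+\kappa A^{-1}\dot\omega$ on $\ker D$ is constant in time.
\item If $\omega$ starts from $\zeta$, then $\omega(t)$ converges in $H$ to the projection of $\zeta$ on $\ker D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Testing with $\dot\omega$ gives the identity in (i). The function $q=\omega+\kappa A^{-1}\dot\omega$ satisfies $A\dot q=D^2\omega$. This gives (iii), and also
\[
\frac{d}{dt}\|q\|_H^2=-2\langle D\omega,Dq\rangle\leq-\|D\omega\|_{L^2}^2+C\|\dot\omega\|_H^2.
\]
Since $2\int_0^\infty\|\dot\omega\|_H^2\leq e(0)$, we obtain (ii). We also see that the decreasing function $e$ is integrable, so $e\to0$.

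For (iv) we may assume $\zeta\perp\ker D$. The operator $A^{-1}D^2$ is self-adjoint on $H$ with kernel $\ker D$. By (ii) and density we may thus assume $A\zeta=D^2\omega_1$ with $\omega_1$ smooth. Then $\omega_1+\int_0^t\omega$ also solves \eqref{lin}. By (i), both $\omega$ and $\dot\omega$ belong to $L^2(\R_+;H)$, so $\omega\to0$.
\end{proof}

\subsection{Displacements that add up}
Let $\D_r$ be the disc of radius $r$ centered at $p_0=(0,\pi)$. For $r\leq2$ it lies in the stagnant region $\mathcal Z=\T^2\setminus\overline{\mathcal O}$. For $1/2\leq r\leq1$ set
\[
K_r=\{\zeta\in H:\ V_0\cdot\nabla\zeta=0,\ \ \zeta\text{ is radial in }\D_r\},
\]
and let $\Pi_r$ be the orthogonal projection on $K_r$. These spaces decrease with $r$, and $K_r=\bigcap_{r'<r}K_{r'}$ for $r>1/2$.

Every element of $K_r$ is a limit of elements of $K_r$ that are smooth in $\D_{3/2}$ and radial in a disc larger than $\D_r$. To see this, compose with a diffeomorphism that is the identity outside $\D_2$ and a slight contraction in $\D_{3/2}$. Then mollify radially, using a cutoff supported in $\D_2$ and equal to one in $\D_{3/2}$, and subtract the mean. It follows that $r\mapsto\Pi_r$ is strongly continuous.

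\begin{lemma}\label{L-add}
There are a regular annulus $\Omega$, a function $w\in C^1(\bar I)$ with nowhere vanishing derivative, radii $1/2<r_1<r_2<\dots<1$, and functions $\zeta_n\in N_n:=K_{r_n}\ominus K_{r_{n+1}}$, such that $\zeta_n\to w(\phi)$ in $L^2(\Omega)$ and
\begin{equation}\label{trace}
\|\omega\|_{L^2(\Omega)}\,\|\zeta_n\|_H\leq C\|\omega\|_H\qquad\text{for all $n$ and all }\omega\in N_n.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. The disc acts on the jet.} Since $\partial\mathcal O$ has measure zero,
\[
\ell(\zeta):=\int_{\mathcal O}\partial_y\zeta=-\int_{\mathcal Z}\partial_y\zeta .
\]
Let $\ell^\sharp\in H$ represent this functional. It does not vanish on $K_1$. Indeed, take a smooth $f$ with $f(0)=1$ and $f(s)=0$ for $s\geq\frac12\min\phi(\cdot,0)$. Multiply $f(\phi)\mathbf 1_{\{0<y<\pi\}}$ by a cutoff in $y$ equal to one for $y\leq1$ and to zero for $y\geq2$, and subtract the mean. The result lies in $K_1$ and has $\ell=2\pi$.

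Thus $\zeta^0=\Pi_{1/2}\ell^\sharp$ satisfies $\ell(\zeta^0)=\|\zeta^0\|_H^2>0$. Test functions supported in $\mathcal Z'=\mathcal Z\setminus\overline{\D}_{1/2}$ belong to $K_{1/2}\cap\ker\ell$, up to constants. Hence $A\zeta^0=0$ in $\mathcal Z'$, and $\zeta^0$ is analytic there.

Suppose that $\zeta^0$ is radial in $\D_1$. Lift $\mathcal Z'$ to a connected perforated strip in $\R^2$. By analyticity, the angular derivatives of $\zeta^0$ about $p_0$ and about $p_0+2\pi e_1$ both vanish in this strip. Taking their difference gives $\partial_y\zeta^0=0$ in $\mathcal Z'$. Also $\int_{\D_{1/2}}\partial_y\zeta^0=0$ by symmetry. So $\ell(\zeta^0)=0$, a contradiction.

Consequently $\zeta^*=(\Pi_{1/2}-\Pi_1)\ell^\sharp$ satisfies $\ell(\zeta^*)=\|\zeta^*\|_H^2>0$. By analyticity and Sard's theorem, regular annuli cover $\mathcal O$ up to a null set. We fix one, $\Omega$, in which $\zeta^*$ is not constant.

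\smallskip
\emph{Step 2. Regularity in $\Omega$.} Let $\zeta\in N:=K_{1/2}\ominus K_1$. In a slightly larger regular annulus $\Omega'$ we have $\zeta=f(\phi)$. Use coordinates $(s,\alpha)$ in $\Omega'$, with $s=\phi$, $\alpha\in\T$ and area element $J\,ds\,d\alpha$. Since $\zeta$ is orthogonal to all test functions in $\Omega'$ depending only on $s$, we have $\int J\,A\zeta\,d\alpha=0$. After inserting cutoffs in $s$, this is a pseudodifferential equation for $f$ with smooth right-hand side. It is elliptic, with principal symbol $|\sigma|^{2\gamma}\int J|\nabla\phi|^{2\gamma}d\alpha$. So $f$ is smooth on $\bar I$. By the closed graph theorem, $O\zeta:=f|_I$ defines a bounded map $N\to H^3(I)$. Hence $O:N\to H^2(I)$ is a Hilbert--Schmidt operator.

\smallskip
\emph{Step 3. Differentiation in the radius.} Set
\[
\tau(r)=\|O(\Pi_{1/2}-\Pi_r)\|_{\rm HS}^2+\|(\Pi_{1/2}-\Pi_r)\zeta^*\|_H^2 .
\]
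This function is continuous and nondecreasing. If $r<r'$ and $E=\Pi_r-\Pi_{r'}$, then by orthogonality
\begin{equation}\label{tau}
\tau(r')-\tau(r)=\|OE\|_{\rm HS}^2+\|E\zeta^*\|_H^2\geq\|OE\zeta^*\|_{H^2(I)}.
\end{equation}
So $F(\tau(r))=O(\Pi_{1/2}-\Pi_r)\zeta^*$ defines a Lipschitz path in the Hilbert space $H^2(I)$. It joins $0$ to the nonconstant function $O\zeta^*$, and it is the integral of its derivative. Hence there is $\tau_*>0$ such that $w=F'(\tau_*)$ exists and is a nonconstant function.

Choose $r_n$ with $\tau(r_n)=(1-2^{-n})\tau_*$. Put $\delta_n=\tau(r_{n+1})-\tau(r_n)$ and
\[
\zeta_n=\delta_n^{-1}(\Pi_{r_n}-\Pi_{r_{n+1}})\zeta^*.
\]
Then $O\zeta_n\to w$. By \eqref{tau}, $\|\zeta_n\|_H\leq\delta_n^{-1/2}$, and $O$ has norm at most $\delta_n^{1/2}$ on $N_n$. This gives \eqref{trace}. Finally, we shrink $I$ so that $w'\neq0$ on $\bar I$.
\end{proof}

\subsection{Proof of Proposition \ref{P-drift}}
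Choose $\theta_n\in[0,1]$ with
\[
\theta_n\to0,\qquad\sum\theta_n=\infty,\qquad\sum\theta_n\|\zeta_n-w(\phi)\|_{L^2(\Omega)}<\infty .
\]
For instance, take $\theta_{n_j}=1/j$ along a sparse subsequence, and $\theta_n=0$ otherwise. Choose also $\tilde\zeta_n\in K_{r_n}$, smooth in $\D_{3/2}$, with $\|\tilde\zeta_n-\zeta_n\|_H\leq2^{-n}$.

Put $r_0=0$. For $n\geq0$ let $W_n$ be a smooth circular flow about $p_0$, with $|W_n|\leq1$, which is nonzero exactly for $r_n<|p-p_0|<r_{n+1}$. With $\eps_n\in(0,1)$ to be chosen, we set
\[
V=V_0+W_0+\sum_{n\geq1}\eps_nW_n,\qquad
\beta=-\sum_n\theta_nD\tilde\zeta_n=-\sum_{m\geq n\geq1}\eps_m\theta_n\,W_m\cdot\nabla\tilde\zeta_n .
\]
If $\eps_n\to0$ fast enough, these series converge absolutely in every $C^j$. Then $V$ is a smooth equilibrium, since it is the sum of $V_0$ and a circular flow supported in $\mathcal Z$. Let $D_n$ be the derivative along the partial sum of $V$ ending with $W_n$. Then $\ker D_n=K_{r_{n+1}}$.

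Let $\omega_n$ be the solution of \eqref{lin} starting from $\zeta_n$. We claim that $\eps_n$ and times $T_n\uparrow\infty$ can be chosen so that
\begin{equation}\label{stages}
\begin{aligned}
\|\omega_n(t)-\zeta_n\|_H&\leq2^{-n}&&\text{for }t\leq T_n,\\
\|\omega_n(t)\|_{L^2(\Omega)}&\leq C&&\text{for }T_n\leq t\leq T_{n+1},\\
\|\omega_n(t)\|_H&\leq2^{-n}&&\text{for }t\geq T_{n+1},
\end{aligned}
\end{equation}
with $C$ independent of $n$.

Take $T_1=1$, and suppose that $\eps_1,\dots,\eps_{n-1}$ and $T_n$ are fixed. Let $\omega^\eps$ start from $\zeta_n$ and solve \eqref{lin} with $D$ replaced by $D_{n-1}+\eps W_n\cdot\nabla$. Its energy is $O(\eps^2)$, because $D_{n-1}\zeta_n=0$. By Lemma \ref{L-lin}(i), as $\eps\to0$ we have $\omega^\eps\to\zeta_n$ in $H$ uniformly on $[0,T_n]$. Also $D_{n-1}\omega^\eps\to0$ and $\kappa\dot\omega^\eps\to0$ in $L^2$, uniformly on $\R_+$.

By Lemma \ref{L-lin}(ii) and (iii), every weak limit of $\omega^\eps(t_\eps)$, for arbitrary times $t_\eps$, therefore lies in $N_n$ and has norm at most $C\|\zeta_n\|_H$. Rellich's theorem and \eqref{trace} give
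\[
\limsup_{\eps\to0}\ \sup_{t\geq0}\|\omega^\eps(t)\|_{L^2(\Omega)}\leq C .
\]
Fix $\eps_n$ so small that $\omega^{\eps_n}$ satisfies the first bound in \eqref{stages} strictly, and the second one strictly for all $t$. Since $\zeta_n\perp\ker D_n$, Lemma \ref{L-lin}(i) and (iv) provide $T_{n+1}\geq T_n+1$ at which $(\omega^{\eps_n},\kappa\dot\omega^{\eps_n})$ is as small as we wish. We require the later $\eps_m$ to be so small that $\omega_n$ is close to $\omega^{\eps_n}$ on $[0,T_{n+1}]$. Lemma \ref{L-lin}(ii) then gives the third bound. Each $\eps_m$ is subject to finitely many conditions, so the claim follows.

Let $\tilde\omega_n$ solve \eqref{lin} starting from $\tilde\zeta_n$. By linearity,
\[
\xi=\sum_n\theta_n(\tilde\zeta_n-\tilde\omega_n)=\sum_n\theta_n(\zeta_n-\omega_n)+(\zeta'-\omega'),
\]
where $\omega'$ starts from $\zeta'=\sum\theta_n(\tilde\zeta_n-\zeta_n)\in H$. By Lemma \ref{L-lin}(iv), $\omega'(t)$ converges in $H$ and each $\omega_n(t)$ tends to zero. For $T_n\leq t<T_{n+1}$ put $M(t)=\sum_{m<n}\theta_m$. Then \eqref{stages}, $\theta_n\to0$ and dominated convergence give
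\[
\sum_m\theta_m(\zeta_m-\omega_m(t))=M(t)w(\phi)+\sum_{m<n}\theta_m(\zeta_m-w(\phi))+o(1)\quad\text{in }L^2(\Omega).
\]
This proves the second assertion.

The square roots of the initial energies of the functions $\theta_n\tilde\omega_n$ are summable. So $\beta+D\xi=-\sum\theta_nD\tilde\omega_n$ and $\kappa\dot\xi$ tend to zero in $L^2$ by Lemma \ref{L-lin}(i). If $\kappa=0$, then $\dot\xi\to0$ by \eqref{xi}. \qed

\section{Proof of Theorem \ref{Th2}}\label{S3}

From now on $\kappa=0$ and $\gamma>2$. We shall construct a smooth planar solution whose flow is asymptotically an unbounded, or oscillating, horizontal shear. On $\T^2$ set
\[
G=A^{-1}\P,\qquad[u,b]=u\cdot\nabla b-b\cdot\nabla u,\qquad\mathcal B(b,b')=G\div(b\otimes b'+b'\otimes b).
\]
The planar MRE read $\partial_tB+[u,B]=0$, $u=\frac12\mathcal B(B,B)$. Since $2\gamma-1>3$,
\begin{equation}\label{smoothing}
\mathcal B:H^s\times H^s\to H^{s+3}\quad\text{is bounded for }s\geq2.
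\end{equation}
Hence the usual $H^s$ transport estimates, $s\geq3$, apply in both time directions. In particular, let $B^1$ be a smooth solution on $[0,T]$. A smooth field that is $\delta$-close in $H^s$ to $B^1(t_0)$, with $\delta$ small, generates a smooth solution on $[0,T]$ that stays $C\delta$-close to $B^1$. Smooth planar solutions are global forward in time by \cite[Theorem 3.1]{BFV}.

\begin{definition}
A profile is a function $g=g(y)\in C_c^\infty((0,1))$ such that
\begin{equation}\label{flat}
|(g^2)^{(j)}|\leq C_{j,\alpha}\,(g^2)^{1-\alpha}\qquad\text{for all }j\geq1,\ 0<\alpha<1.
\end{equation}
A smooth planar solution on $[0,\infty)$ settles to the profile $g$ if there is $c>0$ such that $\|B(t)-ge_1\|_{H^s}\leq C_se^{-ct}$ for all $s$.
\end{definition}

The shear will have the shape
\[
\Gamma(y)=\frac1{4\pi^2}\sum_{j\neq0}ij\,|j|^{-2\gamma}e^{ijy}.
\]
This function belongs to $C^2(\T)$, and it is analytic and nonconstant in $(0,2\pi)$. The first proposition says that an arbitrarily small perturbation of $g_0e_1$ can produce a definite amount of shear.

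\begin{proposition}\label{P-step}
For each integer $s\geq\gamma+4$ there is $K_s\geq1$, depending only on $s$ and $\gamma$, with the following property. Let $g_0$ be a profile, $0<|\theta|\leq1/K_s$ and $\delta>0$. Then there are $\lambda\in(0,\delta)$ and a solution $(B,u)$ settling to some profile, such that
\[
\sup_{t\geq0}\|B(t)-g_0e_1\|_{H^s}\leq\delta,\qquad
\int_0^\infty\|u(t)-\theta\lambda e^{-\lambda t}\,\Gamma e_1\|_{L^\infty}dt\leq K_s|\theta|^{3/2}.
\]
\end{proposition}

The second one allows us to run such solutions one after another.

\begin{proposition}\label{P-glue}
Let $(B^1,u^1)$ settle to $g_0$, let $s\geq6$ be an integer, and let $\eps>0$. There is $\delta>0$ with the following property. If $(B^2,u^2)$ settles to $g$ and $\sup_t\|B^2-g_0e_1\|_{H^s}\leq\delta$, then there is a solution $(B,u)$ settling to $g$ with
\[
\|B(0)-B^1(0)\|_{H^{s-2}}+\int_0^\infty\|u-u^1-u^2\|_{L^\infty}dt\leq\eps .
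\]
\end{proposition}

These are proved in Section \ref{S4} and Subsection \ref{S-glue}, respectively.

\subsection{Construction of the solutions}
\emph{Step 1. The planar field.} Fix $\eps\in(0,1)$ and a large integer $s_1$. Let $\theta_n=\pm1/(n+n_0)$, with $n_0$ large and with arbitrary signs. Let $s_n$ increase to infinity so slowly that $K_{s_n}\leq(n+n_0)^{1/4}$.

Start from $B^{(0)}=0$. Given a settling solution $B^{(n-1)}$, apply Proposition \ref{P-step} to its profile, with $s_n$, $\theta_n$ and a very small $\delta$. Then apply Proposition \ref{P-glue}. We obtain a settling solution $B^{(n)}$ with
\begin{gather*}
\|B^{(n)}(0)-B^{(n-1)}(0)\|_{H^{s_n-2}}\leq2^{-n}\eps,\\
u^{(n)}-u^{(n-1)}=\theta_n\lambda_ne^{-\lambda_nt}\,\Gamma e_1+r_n,\qquad\int_0^\infty\|r_n\|_{L^\infty}dt\leq2(n+n_0)^{-5/4}.
\end{gather*}
Each $r_n$ decays exponentially, and $\lambda_n$ can be taken as small as we wish. So we may require
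\[
\lambda_{n+1}\leq4^{-n}\lambda_n,\qquad\sum_{j>n}\lambda_j\int_0^\infty t\,\|r_n\|_{L^\infty}dt\leq(n+n_0)^{-5/4}.
\]
The data converge in $C^\infty$ to a field whose $H^{s_1-2}$ norm is at most $\eps$. Let $(B^h,u^h)$ be its global smooth solution. By continuous dependence,
\[
u^h=\dot M(t)\,\Gamma(y)e_1+r,\qquad M(t)=\sum_n\theta_n(1-e^{-\lambda_nt}),\qquad r=\sum_nr_n .
\]
For every $n$ we have $|M(t)|\leq\log(n+n_0)+t\sum_{j>n}\lambda_j$. Hence $\int_0^\infty(1+|M|)\|r\|_{L^\infty}dt$ is finite, and tends to zero as $n_0\to\infty$.

Let $X_t$ be the flow of $u^h$. Write $X_t=\Sigma_{M(t)}\circ Y_t$, where $\Sigma_M(x,y)=(x+M\Gamma(y),y)$. Then $|\dot Y_t|\leq C(1+|M|)\|r\|_{L^\infty}$, and the second component satisfies $|\dot Y_t^2|\leq\|r\|_{L^\infty}$. So $Y_t$ converges uniformly to a measure preserving map $Y$, and $|Y-{\rm id}|\leq\eps$ if $n_0$ is large.

Likewise, the flow of $u^{(n)}$ changes $y$ by less than one. Since $B^{(n)}$ settles to a profile supported in $(0,1)$, each $B^{(n)}(0)$ is supported in $\{|y|\leq2\}$. The same is true of $B^h(0)$.

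\smallskip
\emph{Step 2. Mixing.} Suppose that all $\theta_n$ are positive, so that $M(t)\uparrow\infty$. Let $f(t)$ be continuous functions such that $f(t)\circ X_t\to f_0$ uniformly. We claim that
\begin{equation}\label{mix}
f(t)\rightharpoonup\bar f(y),\qquad\text{where}\quad\int_{\T^2}\bar f(y)\varphi(y)=\int_{\T^2}f_0\,\varphi(Y^2)\quad\text{for all }\varphi.
\end{equation}
Indeed, $M(t)|Y_t^2-Y^2|\leq\int_t^\infty M\|r\|_{L^\infty}\to0$. Hence
\[
\int f(t)\,e^{i(jx+j'y)}=\int f_0\,e^{i(jY^1+j'Y^2)}e^{ijM(t)\Gamma(Y^2)}+o(1).
\]
The distribution of $\Gamma(Y^2)$ is absolutely continuous, because $Y$ preserves measure and $\Gamma'\neq0$ almost everywhere. So the integral tends to zero if $j\neq0$, which proves \eqref{mix}. If $f_0$ is smooth, comparing $f_0$ with $f_0\circ Y$ in \eqref{mix} gives
\begin{equation}\label{fbar}
\Big|\bar f(y)-\frac1{2\pi}\int_\T f_0(x,y)\,dx\Big|\leq\eps\|\nabla f_0\|_{L^\infty}.
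\end{equation}

Next write $B^h=ce_1+\nabla^\perp\Phi$ with $\Phi$ periodic. With a suitable additive constant, $\Phi-cy$ is transported by the flow. So $\Phi(t)\circ X_t$ converges uniformly. By \eqref{mix} and \eqref{energy}, $B^h(t)$ converges weakly in $L^2$ to a field $\bar g(y)e_1$.

\smallskip
\emph{Step 3. Proof of {\rm(a)} and {\rm(b)}.} Let $f_0=b(y)\cos x$, where $b\neq0$ is small, smooth, and supported in $\{|y-\pi|<1\}$. Put $f=f_0\circ X_t^{-1}$. The supports of $f$ and $B^h$ are disjoint at all times. Therefore
\[
B=(B^h,1+f),\qquad u=(u^h,0)
\]
is a global smooth solution on $\T^3$. Its datum is as close to $e_3$ as we wish, and it is the unique smooth solution by \cite[Theorem 2.2]{BFV}.

If all $\theta_n$ are positive, then $B(t)\rightharpoonup(\bar g,0,1+\bar f)$. For small $\eps$, \eqref{fbar} gives $\|\bar f\|_{L^2}<\|f_0\|_{L^2}=\|f(t)\|_{L^2}$. As $f$ has zero mean, (a) follows.

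For (b), choose the signs so that both $0$ and $1$ are limit points of the partial sums of $\sum\theta_n$. At the times $t_n=(\lambda_n\lambda_{n+1})^{-1/2}$ we have $M(t_n)-\sum_{j\leq n}\theta_j\to0$. So for smooth $\varphi$, both $\int f_0\,\varphi\circ Y$ and $\int f_0\,\varphi\circ\Sigma_1\circ Y$ are limit points of $\int f(t)\varphi$. Since $f_0\circ\Sigma_{-1}\neq f_0$, we can fix $\varphi$ for which these two numbers differ when $\eps$ is small.

\smallskip
\emph{Step 4. Proof of {\rm(c)}.} It suffices to treat $d=4$. Take all $\theta_n$ positive. Let $f_1,f_2$ be transported by $X_t$, starting from small nonnegative bumps with disjoint supports in $\{|y-\pi|<1\}$, one being a horizontal translate of the other. Since $f_1f_2=0$,
\[
B=(B^h,\ f_2,\ 1+f_1\sin z),\qquad u=(u^h,0,0)
\]
is a global smooth solution on $\T^4$. Its weak limit is $B_\infty=(\bar g,0,\bar f_2,1+\bar f_1\sin z)$, and
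\[
\P\div(B_\infty\otimes B_\infty)=\bar f_1(y)\bar f_2(y)\cos z\ e_4 .
\]
By \eqref{fbar}, this is nonzero for small $\eps$. \qed

\subsection{Proof of Proposition \ref{P-glue}}\label{S-glue}
We shall solve $\partial_tb+[u,b]=F$ backward from $b(\infty)=0$. For integers $j\geq3$,
\begin{equation}\label{transport}
\|b(t)\|_{H^j}\leq\int_t^\infty\exp\Big(C\int_t^{t'}\|u\|_{H^{j+1}}\Big)\|F(t')\|_{H^j}\,dt'.
\end{equation}
The pair $(B,u)=(B^2+b,u^2+w)$ is a solution if and only if
\begin{equation}\label{diff}
\partial_tb+[u^2+w,b]=-[w,B^2],\qquad w=\mathcal B(b,B^2+\tfrac12b).
\end{equation}
Suppose that such a solution has $\|b\|_{H^j}=O(e^{-\nu t})$ for some $j\geq3$ and $\nu>0$. Then $\|w\|_{H^{j+3}}=O(e^{-\nu t})$ by \eqref{smoothing}, and $\|b\|_{H^{j+2}}=O(e^{-\nu t})$ by \eqref{transport}. Iterating, we find:
\begin{equation}\label{boot}
\text{if $b$ decays exponentially in $H^3$, then $B$ is smooth and settles to $g$.}
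\end{equation}

Let $L_0=-Gg_0^2\partial_x^2$. A direct computation gives $\mathcal B([w,g_0e_1],g_0e_1)=L_0w$ for divergence free $w$. On divergence free fields of zero mean in $H^s$, the operator $L_0$ is compact. Its spectrum is real, since it is symmetric for the $\dot H^\gamma$ product. Fix $\nu>0$ outside the spectrum and smaller than the decay rate of $B^1$. Set
\[
\|w\|_{(j)}=\sup_{t\geq T}e^{\nu(t-T)}\|w(t)\|_{H^j}.
\]
The operator $w\mapsto w-L_0\int_t^\infty w$ has a right inverse $\mathcal S$, bounded for $\|\cdot\|_{(s)}$ uniformly in $T$. Indeed, with $\zeta=-\int_t^\infty w$ we must solve $\dot\zeta+L_0\zeta=F$. We integrate forward from $T$ on the spectral subspace above $\nu$, and backward from infinity on the one below $\nu$.

Note that $\|u^2\|_{H^s}\leq C\delta$. Let $\|w\|_{(s)}\leq\varrho$, with $\varrho$ and $\delta$ small, and let $b=b[w]$ be the decaying solution of the first equation in \eqref{diff}. By \eqref{transport},
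\[
\|b[w]\|_{(s-1)}\leq C\varrho,\qquad\|b[w]-b[w']\|_{(s-2)}\leq C\|w-w'\|_{(s)}.
\]
The second equation in \eqref{diff} becomes $w-L_0\int_t^\infty w=\mathcal R(w)$, where
\[
\mathcal R(w)=\mathcal B\big(b,B^2-g_0e_1+\tfrac12b\big)+\mathcal B\Big(g_0e_1,\int_t^\infty\big([w,B^2-g_0e_1]+[u^2+w,b]\big)\Big).
\]
We estimate the arguments of $\mathcal B$ in $H^{s-3}$ and use \eqref{smoothing}. This shows that $\mathcal R$ is Lipschitz for $\|\cdot\|_{(s)}$, with constant $C(\varrho+\delta)$ and $C$ independent of $T$.

Let $\mathcal R_0$ be the same map with $(g_0e_1,0)$ in place of $(B^2,u^2)$. Then $u^1-L_0\int_t^\infty u^1=\mathcal R_0(u^1)$. Fix $\varrho$ small, and then $T$ so large that $\|u^1\|_{(s)}\leq\varrho/2$. The same estimates give
\[
\|b[u^1]-(B^1-g_0e_1)\|_{(s-2)}+\|\mathcal R(u^1)-\mathcal R_0(u^1)\|_{(s)}\leq C\delta.
\]
For small $\delta$, the contraction $w\mapsto u^1+\mathcal S(\mathcal R(w)-\mathcal R_0(u^1))$ therefore has a fixed point with $\|w-u^1\|_{(s)}\leq C\delta$.

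We obtain a solution $B=B^2+b[w]$ on $[T,\infty)$. It is smooth and settles to $g$ by \eqref{boot}, and $\|B(T)-B^1(T)\|_{H^{s-2}}\leq C\delta$. So it extends backward to $[0,T]$, where it stays $C_T\delta$-close to $B^1$ in $H^{s-2}$. The proposition follows by taking $\delta$ small. \qed

\section{Proof of Proposition \ref{P-step}}\label{S4}

We add to $g_0e_1$ a thin band of weak field carrying a tilted wave of high frequency $k$. As the wave decays, its Maxwell stress drives a mean shear.

Put $m=s+1$ and $N=2m^2$. Define $\eta>0$ and $\sigma=\pm1$ by $\theta=-2^{\gamma-1}\pi\sigma\eta^2$. Choose a profile $h$, supported in $(0,\eta)$ and away from the support of $g_0$, with $h^2=3\cdot2^\gamma$ on some interval. A standard bump with ends of the form $e^{-1/y}$ will do. Choose a smooth $a(y)$ supported in that interval, with $\int a^2dy=1$. For a large integer $k$ set
\[
g=k^Ng_0+k^{\gamma-1}h.
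\]
We construct a solution settling to $g$, and rescale it at the end.

In this section $C$, $\lesssim$ and $\sim$ involve constants depending only on $\gamma$ and $m$. All statements hold for $k$ large depending on $g_0,h,a,\eta$, and $o(1)$ refers to $k\to\infty$. All fields are $2\pi/k$-periodic in $x$.

\subsection{The Lagrangian formulation}
Let $\mathcal H$ be the space of divergence free fields in $H^\gamma(\T^2)$ with zero mean, with the inner product $\langle A\,\cdot,\cdot\rangle$. Let $\mathcal Q$ be the symmetric bilinear map with $\mathcal Q(\zeta,\zeta)=-\nabla\Delta^{-1}\det\nabla\zeta$. Since $H^{\gamma-1}$ is an algebra, for small $v\in\mathcal H$ the equation
\[
\zeta=v+\mathcal Q(\zeta,\zeta)
\]
has a unique small solution $\zeta(v)\in H^\gamma$, depending smoothly on $v$. Then $X={\rm id}+\zeta(v)$ is an area preserving $C^1$ diffeomorphism. The range of $d\zeta(v)$ is the kernel of the linearized constraint, namely $\{w\circ X:w\in\mathcal H\}$. Define
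\[
\mathfrak g_v(v_1,v_2)=\big\langle(d\zeta(v)v_1)\circ X^{-1},\ (d\zeta(v)v_2)\circ X^{-1}\big\rangle_{\mathcal H}.
\]

This form depends smoothly on $v$. To see it, write $\gamma=n+\alpha$ with $n$ an integer and $0\leq\alpha<1$. If $\alpha=0$, then $\|w\|_{\mathcal H}=\|\nabla^nw\|_{L^2}$. Otherwise
\[
\|w\|_{\mathcal H}^2=c\int_{\T^2}\int_{\R^2}\frac{|\nabla^nw(p)-\nabla^nw(p')|^2}{|p-p'|^{2+2\alpha}}\,dp'dp.
\]
Under the change of variables $X$, the gradient becomes $({\rm cof}\,\nabla X)\nabla$. This operator is affine in $\zeta$, and bounded from $H^j$ to $H^{j-1}$ for real $j\in[1,\gamma]$. The kernel is multiplied by $(|p-p'|/|X(p)-X(p')|)^{2+2\alpha}$, which is a smooth function of small $\zeta\in W^{1,\infty}$ with values in $L^\infty$. This proves smoothness.

Hence the identity $\mathfrak g_v(\mathcal K(v)F,v')=\langle F,d\zeta(v)v'\rangle$, for all $v'\in\mathcal H$, defines a smooth family of operators $\mathcal K(v):H^{-\gamma}\to\mathcal H$, with $\mathcal K(0)=G$. The maps $\zeta$ and $\mathcal K$ commute with translations, and depend neither on $g$ nor on $k$.

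If $B=X_*(ge_1)$, then $B\circ X=g\,\partial_xX$. A change of variables gives
\[
\langle\div(B\otimes B),w\rangle=\langle g^2\partial_x^2\zeta,\ w\circ X\rangle .
\]
Thus $B$ and $u=\dot\zeta\circ X^{-1}$ solve MRE if $\dot v=\mathcal K(v)g^2\partial_x^2\zeta(v)$. We write this as
\begin{equation}\label{ODE}
\dot v+Lv=\mathcal N(v),
\end{equation}
where, with $\zeta=\zeta(v)$,
\[
L=-Gg^2\partial_x^2,\qquad\mathcal N(v)=(\mathcal K(v)-G)\,g^2\partial_x^2\zeta+Gg^2\partial_x^2\mathcal Q(\zeta,\zeta).
\]
The operator $L$ is bounded, self-adjoint and nonnegative on $\mathcal H$. Its norm may be very large, and the estimates below do not involve it.

\subsection{Uniform estimates}
Let $\rho=g^2+k^{2\gamma-2}$, and define
\begin{gather*}
\|f\|_\pm^2=\sum_{|\alpha|\leq m}k^{-2|\alpha|}\|\partial^\alpha f\|_{H^{\pm\gamma}}^2,\qquad
\|f\|_*=\|\rho\,\partial_x^2f\|_-+\|f\|_+,\\
|f|_q=\|(1-k^{-2}\Delta)^{q/2}f\|_{L^2}.
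\end{gather*}
If $f$ has zero average in $x$, its frequencies have size at least $k$. In that case $\|f\|_\pm\sim k^{\pm\gamma}|f|_{m\pm\gamma}$. It follows that, for every $f$,
\begin{equation}\label{basic}
k^{2\gamma-2}\|\partial_x^2f\|_-\lesssim\|f\|_+,\qquad\|g^2\partial_x^2f\|_-+\|g\,\partial_xf\|_{L^2}\lesssim\|f\|_* .
\end{equation}
For the last term we used $\|g\partial_xf\|_{L^2}^2\leq-\langle\rho\partial_x^2f,f\rangle$.

By \eqref{flat} with $\alpha=1/(4N)$, we have $\rho^{(j)}/\rho=O(k^{1/2})$ for each $j\geq1$. Put $\rho_j=k^{-j}\rho^{(j)}/\rho$. Then $(k^{-1}\partial_y)^i\rho_j=o(1)$ uniformly, for all $i\geq0$. By the Leibniz rule, interpolation and duality,
\begin{equation}\label{slow}
|\rho_jf|_q\leq o(1)\,|f|_q\qquad\text{for each }j\geq1\text{ and }q\in\R.
\end{equation}

\begin{lemma}\label{L-nonlin}
For divergence free $v$ of zero mean we have $\|v\|_*\sim\|Lv\|_++\|v\|_+$, and this also holds with $m$ replaced by $0$. If $\|v\|_+$ and $\|v'\|_+$ are at most $1/C$, then
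\begin{gather*}
\|\zeta(v)\|_+\lesssim\|v\|_+,\qquad\|\zeta(v)-v\|_*\lesssim\|v\|_+\|v\|_*,\\
\|\mathcal N(v)-\mathcal N(v')\|_+\lesssim(\|v\|_++\|v'\|_+)\|v-v'\|_*+(\|v\|_*+\|v'\|_*)\|v-v'\|_+ .
\end{gather*}
\end{lemma}

\begin{proof}
If $\div v=0$, then $F=\rho\partial_x^2v$ satisfies $\div F=k\rho_1F_2$. By \eqref{slow}, $\|F-\P F\|_-\leq o(1)\|F\|_-$. Hence $\|F\|_-\sim\|GF\|_+$, and the first assertion follows from \eqref{basic}.

We claim next that, for arbitrary fields $\zeta,\zeta'$,
\begin{equation}\label{Q}
\|\mathcal Q(\zeta,\zeta')\|_+\lesssim\|\zeta\|_+\|\zeta'\|_+,\qquad
\|\mathcal Q(\zeta,\zeta')\|_*\lesssim\|\zeta\|_*\|\zeta'\|_++\|\zeta\|_+\|\zeta'\|_* .
\end{equation}
The first bound follows from the Leibniz rule. For the second, put $q=m-\gamma$ and $F=\rho\partial_x^2\mathcal Q(\zeta,\zeta')$. Up to terms of the form $k\rho_1F$, the curl of $F$ vanishes and its divergence is a sum of terms $\rho\partial_x^2(\nabla\zeta\,\nabla\zeta')$. We have $|F|_q\lesssim k^{-1}(|\div F|_{q-1}+|\curl F|_{q-1})$. So \eqref{slow} gives
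\[
|F|_q\lesssim k^{-1}|\rho\,\partial_x^2(\nabla\zeta\,\nabla\zeta')|_{q-1}.
\]
Since $\gamma>2$, we have $k^{-|\alpha|}\|\partial^\alpha\nabla\zeta'\|_{L^\infty}\lesssim\|\zeta'\|_+$ for $|\alpha|\leq m$. Hence multiplication by $\nabla\zeta'$ or by $k^{-1}\partial_x\nabla\zeta'$ has norm $\lesssim\|\zeta'\|_+$ for $|\cdot|_{q-1}$. Moreover,
\[
k\,|\rho\partial_x\nabla\zeta|_{q-1}\leq|\rho\partial_x^2\nabla\zeta|_{q-1}\lesssim k\,|\rho\partial_x^2\zeta|_q .
\]
Expanding $\partial_x^2$, and using the same bounds with $\zeta$ and $\zeta'$ exchanged, we obtain \eqref{Q}.

By absorption, \eqref{Q} gives the stated bounds on $\zeta(v)$, and also
\begin{align*}
\|\zeta(v)-\zeta(v')\|_+&\lesssim\|v-v'\|_+,\\
\|\zeta(v)-\zeta(v')\|_*&\lesssim\|v-v'\|_*+(\|v\|_*+\|v'\|_*)\|v-v'\|_+ .
\end{align*}
Since $\mathcal K$ commutes with translations, $(\partial/k)^\alpha(\mathcal K(v)F)$ is a sum of terms
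\[
d^j\mathcal K(v)\big[(\partial/k)^{\alpha_1}v,\dots,(\partial/k)^{\alpha_j}v\big](\partial/k)^{\alpha_0}F,\qquad\alpha_0+\dots+\alpha_j=\alpha.
\]
Therefore $\|(\mathcal K(v)-\mathcal K(v'))F\|_+\lesssim\|v-v'\|_+\|F\|_-$. Together with \eqref{basic} and \eqref{Q}, these bounds give the estimate for $\mathcal N$.
\end{proof}

For functions on $\R_+$ with values in $\mathcal H$, set
\[
\|v\|_{\mathcal X}^2=\int_0^\infty e^{2t}\big(\|v\|_*^2+\|\dot v\|_+^2\big)dt,\qquad\|f\|_{\mathcal Y}^2=\int_0^\infty e^{4t}\|f\|_+^2\,dt .
\]
Then $\sup_te^t\|v\|_+\lesssim\|v\|_{\mathcal X}$. So in a small ball of $\mathcal X$, Lemma \ref{L-nonlin} gives
\begin{equation}\label{NXY}
\|\mathcal N(v)-\mathcal N(v')\|_{\mathcal Y}\lesssim(\|v\|_{\mathcal X}+\|v'\|_{\mathcal X})\|v-v'\|_{\mathcal X}.
\end{equation}
The difference between the two exponential weights takes the place of a spectral gap.

\begin{lemma}\label{L-inv}
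The operator $\partial_t+L$ has a right inverse $\mathcal T:\mathcal Y\to\mathcal X$ of norm at most $C$.
\end{lemma}

\begin{proof}
Let $\ad$ denote the commutator with $k^{-1}\partial_y$. Call a function $S$ of $L$ \emph{admissible} if $\|\ad^jS\|_{\mathcal H\to\mathcal H}\leq C$ for $0\leq j\leq m$. Products of admissible operators are admissible. Since $L$ commutes with $\partial_x$, admissible operators are bounded for $\|\cdot\|_+$.

For $j\geq1$ we have $\ad^jL=-G\rho_j\rho\,\partial_x^2$. By \eqref{slow} and Lemma \ref{L-nonlin},
\begin{equation}\label{adL}
\|(\ad^jL)v\|_{\mathcal H}\lesssim\|(1+L)v\|_{\mathcal H}.
\end{equation}
Thus $R=(1+L)^{-1}$ is admissible, by repeated use of $\ad R=-R(\ad L)R$. Duhamel's formula gives $\|\ad^je^{i\tau R}\|\lesssim(1+|\tau|)^j$. By Fourier inversion, $\psi(R)$ is admissible whenever $\|\psi\|_{C^{m+2}([0,1])}\leq C$.

Let $\vartheta$ be smooth, equal to one on $(-\infty,4/3]$ and to zero on $[5/3,\infty)$. Extend $f$ by zero to $t<0$, and set
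\[
\mathcal Tf(t)=\int_{-\infty}^te^{-(t-t')L}(1-\vartheta(L))f(t')\,dt'-\int_t^\infty e^{-(t-t')L}\vartheta(L)f(t')\,dt'.
\]
This is a right inverse. Apply $1+L$, and conjugate the first term by $e^t$ and the second by $e^{2t}$. We obtain the Fourier multipliers in time
\[
\frac{(1+L)(1-\vartheta(L))}{i\tau-1+L}\qquad\text{and}\qquad\frac{(1+L)\vartheta(L)}{i\tau-2+L}.
\]
They are admissible, uniformly in $\tau$. For $|\tau|\leq1$, they are smooth functions of $R\in[0,1]$ with uniform bounds. For $|\tau|\geq1$ and $c=1,2$, the operator $(1+L)(i\tau-c+L)^{-1}$ is bounded by the spectral theorem, and then admissible by \eqref{adL}.

Plancherel's theorem now bounds $e^t\|(1+L)\mathcal Tf\|_+$ in $L^2(\R_+)$ by $C\|f\|_{\mathcal Y}$. Since $R$ is admissible, Lemma \ref{L-nonlin} and the equation give the bound in $\mathcal X$.
\end{proof}

\subsection{The solution and its mean flow}
\emph{Step 1. Existence.} Define
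\[
U=k^{-\gamma-1}\nabla^\perp\big(a(y)\cos k(x+\sigma y)\big),\qquad v^0=\eta\,e^{-3t}U.
\]
Then $\|U\|_*\leq C$. On the support of $a$ we have $g^2=3\cdot2^\gamma k^{2\gamma-2}$, so $LU=3(2k^2)^\gamma A^{-1}U$. The Fourier coefficients of $U$ have first index $\pm k$, and decay rapidly away from $\pm(k,\sigma k)$. Hence $\|LU-3U\|_+=o(1)$.

By \eqref{NXY} and Lemma \ref{L-inv}, if $\eta\leq1/C$ and $k$ is large, the equation
\[
v^1=\mathcal T\big(\mathcal N(v^0+v^1)-\eta e^{-3t}(LU-3U)\big)
\]
has a solution with $\|v^1\|_{\mathcal X}\leq C\eta^2$. Then $v=v^0+v^1$ solves \eqref{ODE}. Let $(B,u)$ be the corresponding solution of MRE. Since $\|\zeta(t)\|_+\lesssim\eta e^{-t}$, the difference $B-ge_1$ decays exponentially in $H^3$. By \eqref{boot} with $B^2=ge_1$, the solution is smooth and settles to $g$.

\smallskip
\emph{Step 2. The velocity.} The average of $u$ in $x$ has the form $\bar u(t,y)e_1$. We have $\|u\|_{\mathcal H}\lesssim\|\dot v\|_+$, and $u-\bar ue_1$ has frequencies of size at least $k$. So
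\[
\int_0^\infty\|u-\bar ue_1\|_{L^\infty}dt\lesssim k^{1-\gamma}=o(1).
\]
Averaging the first component of the momentum equation gives
\[
\bar u(y)=\int_{\T^2}\Gamma(y-y')B_1B_2\,dp'=\int_{\T^2}\Gamma(y-y'-\zeta_2)\,g^2\,\partial_x\zeta_1\,\partial_x\zeta_2\,dp'.
\]
Here we changed variables by $X$, and dropped the exact $x$-derivative $g^2\Gamma(y-y'-\zeta_2)\partial_x\zeta_2$. By \eqref{basic} and Lemma \ref{L-nonlin},
\[
\|g\partial_xv^0\|_{L^2(\R_+\times\T^2)}\lesssim\eta,\qquad\|g\partial_x(\zeta-v^0)\|_{L^2(\R_+\times\T^2)}\lesssim\eta^2.
\]
Also $|\zeta_2|\lesssim\eta$, and $|y'|\leq\eta$ on the support of $v^0$. Therefore, up to an error $O(\eta^3)$ in $L^1(\R_+;L^\infty)$, the function $\bar u$ equals
\[
\Gamma(y)\int_{\T^2}g^2\,\partial_xv_1^0\,\partial_xv_2^0=-3\cdot2^\gamma\pi\sigma\eta^2e^{-6t}\,\Gamma(y)=6\theta e^{-6t}\,\Gamma(y).
\]
We conclude that
\begin{equation}\label{mean}
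\int_0^\infty\|u-6\theta e^{-6t}\,\Gamma e_1\|_{L^\infty}dt\leq C|\theta|^{3/2}.
\end{equation}

\smallskip
\emph{Step 3. Rescaling.} The pair $\tilde B(t)=k^{-N}B(k^{-2N}t)$, $\tilde u(t)=k^{-2N}u(k^{-2N}t)$ is again a solution. It settles to the profile $k^{-N}g$. By \eqref{mean}, $\tilde u$ satisfies the required estimate with $\lambda=6k^{-2N}$. It remains to show that
\[
\tilde B=X_*(g_0e_1)+k^{\gamma-1-N}X_*(he_1)
\]
tends to $g_0e_1$ in $H^{m-1}$, uniformly in time. In the rest of the proof, the constants in $O(\cdot)$ may depend on $g_0$ and $h$.

We have $|\nabla^{j+1}X|\lesssim k^j$ for $0\leq j\leq m$, and likewise for $X^{-1}$. So both push-forwards are $O(k^m)$ in $H^m$, and the second term tends to zero. Next, by \eqref{energy},
\[
\|g\partial_x\zeta(t)\|_{L^2}^2=\|B(t)\|_{L^2}^2-\|ge_1\|_{L^2}^2=2\int_t^\infty\|u\|_{\mathcal H}^2\leq C.
\]
Hence $\|g_0\partial_x\zeta\|_{L^2}=O(k^{-N})$.

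Since $u$ has a periodic stream function, $\int_\T X_2\,\partial_xX_1\,dx$ is constant in time for each $y$. Letting $t\to\infty$ gives $\int_\T\zeta_2(1+\partial_x\zeta_1)\,dx=0$. So $\zeta_2(\cdot,y)$ vanishes somewhere, and Poincar\'e's inequality gives $\|g_0\zeta_2\|_{L^2}=O(k^{-N})$. Therefore
\begin{align*}
\|X_*(g_0e_1)-g_0e_1\|_{L^2}^2&=\|g_0\partial_x\zeta\|_{L^2}^2+2\int g_0(y)\big(g_0(y)-(1+\partial_x\zeta_1)\,g_0(y+\zeta_2)\big)\\
&=O(k^{-N}).
\end{align*}
By interpolation, the $H^{m-1}$ norm of this difference is $O(k^{-N/(2m)+m-1})=O(k^{-1})$. This completes the proof of Proposition \ref{P-step}, and of Theorem \ref{Th2}. \qed

\appendix
\section{A steady jet with a stagnant strip}\label{A}

Here we prove Proposition \ref{P-jet}.

\smallskip
\emph{Step 1. A minimization problem.} On the cylinder $(\R/\Lambda\Z)\times\R$, and for $0<\delta\leq1/4$, we minimize
\[
J_\delta(\phi)=\int|\nabla\phi|^2+\phi^2\big(1+\delta\log^4|\phi|\big)\qquad\text{subject to }\|\phi\|_{L^4}=1.
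\]
A fixed bump shows that the infimum is bounded independently of $\Lambda\geq1$ and $\delta$. Competitors independent of $x$ have $J_\delta\geq c\sqrt\Lambda$, by the Sobolev inequality on $\R$. We fix $\Lambda$ so large that they cannot be minimizers.

By Steiner symmetrization we may restrict to $\phi\geq0$, even in both variables, and nonincreasing in $|y|$ and in $|x|\leq\Lambda/2$. Sets of such functions that are bounded in $H^1$ are precompact in $L^4$. Indeed, $\int\phi^2dx\leq C/|y|$, so Ladyzhenskaya's inequality on strips of unit height gives $\int_{|y|>R}\phi^4\leq C/R$. Hence a minimizer exists. It solves
\[
\Delta\phi=F(\phi),\qquad F(s)=s\big(1+\delta\log^4s+2\delta\log^3s\big)-\mu s^3,
\]
with $0<\mu\leq CJ_\delta(\phi)$.

By elliptic regularity, $\phi$ is bounded in $C^1$ uniformly in $\delta$, tends to zero at infinity, and is analytic where it is positive. As $\delta\to0$, a subsequence converges in $L^4$ and locally uniformly to a nonzero nonnegative solution of $\Delta\phi=\phi-\mu_0\phi^3$. This limit is positive by the strong maximum principle. So we can fix $\delta>0$ such that $\phi>0$ on $\{y=0\}$.

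\smallskip
\emph{Step 2. Compact support.} Let $\psi(y)=\exp(-(y_1-y)^{-2})$ for $y<y_1$, and $\psi=0$ for $y\geq y_1$. If $\tau$ is small, then $\psi''\leq F(\psi)$ for $y\geq y_1-\tau$, and $F$ is increasing on $[0,\psi(y_1-\tau)]$. If $y_1$ is large, then $\phi\leq\psi(y_1-\tau)$ for $y\geq y_1-\tau$. The maximum principle gives $\phi\leq\psi$ there. Hence $\phi=0$ for $|y|\geq y_1$.

\smallskip
\emph{Step 3. Smoothness.} Fix a small $\alpha>0$ and a point $p$ where $a=\phi(p)>0$ is small. Let $S(r)$ be the supremum of $\phi$ on the disc of radius $r$ about $p$. Since $|F(s)|\leq C_\alpha s^{1-\alpha}$ on the range of $\phi$, and $S\geq a$, Harnack's inequality gives
\[
S(r)\leq Ca+C_\alpha r^2a^{-\alpha}S(2r).
\]
Iterating $\lceil1/\alpha\rceil$ times from $r=a^\alpha$, we get $S(a^\alpha)\leq C_\alpha a$.

So $\phi(p+a^\alpha\,\cdot)/a$ and its Laplacian are bounded in the unit disc, uniformly in $p$. This function equals one at the center, hence it is at least $1/2$ in a disc of fixed size. There it solves a semilinear equation whose nonlinearity has uniformly bounded derivatives of every order. Interior estimates give
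\[
|\nabla^j\phi(p)|\leq C_{j,\alpha}\,\phi(p)^{1-j\alpha}.
\]
As $\alpha$ is arbitrary, all derivatives of $\phi$ tend to zero at $\{\phi=0\}$. Thus $\phi\in C^\infty$.

\smallskip
\emph{Step 4. Conclusion.} Rescale so that the period in $x$ divides $2\pi$ and the support lies in $\{|y|\leq1\}$, and regard $\phi$ as a function on $\T^2$. By monotonicity, $\mathcal O$ has the stated form, and in particular it is connected. Since $\Delta\phi$ is a function of $\phi$, the field $V_0=\nabla^\perp\phi$ is an equilibrium.

Suppose that $V_0\cdot\nabla P_0$ vanishes on an open subset of $\mathcal O$, hence on all of $\mathcal O$. Then $P_0$ is a function of $\phi$ near each regular streamline. By Bernoulli's law $|V_0|$ is constant along that streamline, and hence so is its curvature $|\nabla P_0|/|V_0|^2$.

For almost every $s\in(0,\min\phi(\cdot,0))$, the level set $\{\phi=s\}$ contains a noncontractible regular streamline in $\{0<y<1\}$. Having constant curvature, it is a horizontal line. By analyticity $\partial_x\phi\equiv0$, which contradicts Step 1. \qed

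\end{document}
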